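\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem*{maintheorem}{Theorem A}
\newtheorem*{corollaryb}{Corollary B}
\newtheorem*{corollaryc}{Corollary C}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde{g}}
\newcommand{\Ro}{\mathring{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Ricci-flat quasi-ALE manifolds with generic holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conjecture of Bando, Kasue, and Nakajima, that a simply-connected Ricci-flat space asymptotic to a flat cone has special holonomy, is shown to fail when it is extended from ALE 4-manifolds to quasi-ALE manifolds. In each dimension $n = 6a \geq 24$ we construct complete simply-connected Ricci-flat manifolds with holonomy $SO(n)$ which are asymptotic to a quotient of $\C^{3a}$ by a finite subgroup of $SU(3a)$, and whose models at infinity are all Calabi-Yau. These manifolds are linearly stable and are not spin. They are obtained by resolving three singular subspaces with respect to complex structures which are compatible in pairs, but not all together. The equations are solved near each subspace by K\"ahler methods, and globally by means of a Hardy inequality for the Lichnerowicz Laplacian.
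\end{abstract}

\section{Introduction}

When a non-collapsed sequence of Einstein metrics develops an orbifold singularity, a magnified view of the degeneration shows a complete Ricci-flat space asymptotic to a flat cone $\R^n / \Gamma$. Whatever one can prove about the degeneration is limited by what one knows about these bubbles, and the guiding expectation has been that they all come from special holonomy.

In dimension 4 a bubble is asymptotically locally Euclidean (ALE). The hyperk\"ahler ones were classified by Kronheimer \cite{Kronheimer1}, \cite{Kronheimer2}, and their quotients by Wright \cite{Wright} and \c{S}uvaina \cite{Suvaina}. Bando, Kasue, and Nakajima \cite{BKN} conjectured that there are no others. This is known for spin manifolds with $\Gamma < SU(2)$ and the compatible spin structure at infinity \cite{Nakajima}, and for toric metrics with $\Gamma < SU(2)$ \cite{ADN}. In higher dimensions the cone need not have an isolated singularity, and the ALE condition is replaced by Joyce's quasi-ALE (QALE) condition \cite{Joyce}: along each singular subspace of the cone, the manifold approaches the product of that subspace with a fixed ALE space. To our knowledge, every simply-connected Ricci-flat ALE or QALE manifold found so far carries a parallel spinor (see \cite{Joyce}, \cite{CDR}, \cite[Remark 1.4]{KP}).

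We show that for QALE manifolds this is not a general law:

\begin{maintheorem}
Let $a \geq 4$ and $n = 6a$. There is a subgroup $\Gamma \cong \Z_{2a} \times \Z_{2a}$ of $SU(3a)$, and a simply-connected $n$-manifold $M$ which is not spin, such that for every small $\eps > 0$ the manifold $M$ carries a complete Ricci-flat metric with the following properties.
\begin{itemize}
\item[(i)] It is QALE of order $a - \frac{3}{2}$ and asymptotic to $\C^{3a} / \Gamma$. The cone has three singular subspaces, and the transverse models along them are Calabi's metrics on $\mathcal{O}(-2a) \to \CP^{2a - 1}$, of sizes $\eps$, $\eps$, and $1$.
\item[(ii)] Its holonomy group is $SO(n)$.
\item[(iii)] It is strictly linearly stable: there is a $c > 0$ such that
\[
\int_M \langle \Delta_L h, h \rangle \, d\mu \geq c \int_M \rho^{-2} |h|^2 \, d\mu
\]
for all compactly supported symmetric 2-tensors $h$. Here $\Delta_L$ is the Lichnerowicz Laplacian and $\rho$ is one plus the distance to a point.
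\end{itemize}
\end{maintheorem}

Thus the cone has parallel spinors, and so does every limit of the metric at infinity, while $M$ itself has no spinors at all.

\begin{remark}
Theorem~A does not decide the original conjecture, or its ALE version in any dimension. The non-compactness of the singular set is essential to the proof.
\end{remark}

\begin{remark}
Ricci-flat metrics with Euclidean volume growth and generic holonomy go back to B\"ohm \cite{Bohm}, but the cones of his examples are not flat. The metrics of Li \cite{Li}, Sz\'ekelyhidi \cite{Szekelyhidi}, and Conlon-Rochon \cite{CR} on $\C^3$ include examples with a flat singular cone, but they are K\"ahler. The idea of resolving a flat orbifold with mutually incompatible complex structures is not new: it was studied for $T^4 / \Z_2$ by Brendle and Kapouleas \cite{BK}, following a question of Page, and there it meets an obstruction. Obstructions of the same kind were found at isolated singular points by Biquard \cite{Biquard} and, for Calabi's metric, by Morteza and Viaclovsky \cite{MV}. They come from the freedom to rescale the bubble. In our situation the size of each bubble is held fixed at infinity, and the linearized operator is invertible.
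\end{remark}

Two consequences will be derived in Section~\ref{S:Consequences}. Metrics with parallel spinors are linearly stable \cite{DWW}, and the converse is a well-known question for compact manifolds (see \cite{DWW}, \cite{Acharya}). The first corollary answers its analogue for bubbles.

\begin{corollaryb}
In every dimension $n \geq 24$ there is a complete, simply-connected, linearly stable Ricci-flat manifold whose tangent cone at infinity is $\R^n / \Gamma$ for a finite group $\Gamma$, and which has no parallel spinor.
\end{corollaryb}

\begin{corollaryc}
The cone $\R^{6a} / \Gamma$ of Theorem~A is a non-collapsed pointed limit of smooth complete Ricci-flat manifolds, but it has no crepant resolution with respect to any orthogonal complex structure for which $\Gamma < SU(3a)$.
\end{corollaryc}

\section{QALE Spaces and the Calabi Metric}

We need the QALE condition only in its simplest case. Let $\Gamma < SO(n)$ be finite and abelian. Call a non-zero subspace $V \subset \R^n$ an \emph{axis} if it is the fixed space of some non-identity element, and suppose that distinct axes meet only at the origin. The subgroup $\Gamma_V$ which fixes $V$ pointwise then acts freely on $V^\perp \setminus 0$. Suppose that for each axis we are given an ALE manifold $B_V$ with an isometric action of $\Gamma / \Gamma_V$, and an equivariant proper map $B_V \to V^\perp / \Gamma_V$ which is a diffeomorphism away from the origin and provides the coordinates at infinity.

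\begin{definition}
A Riemannian manifold $(M, g)$ is \emph{QALE of order $\nu$}, with transverse models $B_V$, if there is a proper map $\pi: M \to \R^n / \Gamma$ such that for each axis $V$:
\begin{itemize}
\item[(i)] away from the origin and the other axes, $\pi$ is identified with the natural map $(V \times B_V) / (\Gamma / \Gamma_V) \to \R^n / \Gamma$; and
\item[(ii)] over any closed cone which meets the other axes only at the origin, the difference between $g$ and the product metric on $V \times B_V$ is $O(|\pi|^{-\nu})$ at infinity, together with all of its derivatives.
\end{itemize}
\end{definition}

Joyce's definition is given for K\"ahler metrics and prescribes the decay rates particular to that case. We leave the rate as a parameter, as is usual for ALE spaces.

Throughout the paper $a \geq 4$, $k = 2a$, and $\zeta = e^{2\pi i / k}$. We write $dd^c = \frac{i}{2} \partial \bar\partial$, and $\Box = \tr_\omega dd^c$ for the complex Laplacian of a K\"ahler form $\omega$. The letters $c$ and $C$ denote positive constants which do not depend on $\eps$.

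Let $B$ be the blow-up of $\C^k / \langle \zeta \rangle$ at the origin, which is the total space of $\mathcal{O}(-k) \to \CP^{k - 1}$. Define $\psi$ by
\[
s \psi'(s) = (1 + s^k)^{1/k}, \qquad \psi(s) = s + O(s^{1 - k}) \quad \text{as } s \to \infty,
\]
and put $\psi_\eps(s) = \eps^2 \psi(s / \eps^2)$. Near $s = 0$, the function $\psi(s) - \log s$ is a smooth function of $s^k$. The form $dd^c \psi_\eps(|z|^2)$ extends to a K\"ahler form on $B$ whose volume form is the Euclidean one away from the zero section. This is Calabi's Ricci-flat ALE metric of size $\eps$ \cite{Calabi}, and we denote the resulting space by $B_\eps$.

The function $r = (\eps^{2k} + |z|^{2k})^{1/2k}$ is smooth on $B_\eps$ and satisfies $|\nabla r| \leq 1$. Balls of radius $cr$ have uniformly bounded geometry after rescaling to unit size. For a tensor $T$, the notation $T = O_r(f)$ will mean that $r^j |\nabla^j T| \leq C_j f$ for all $j \geq 0$. On functions of $y = r^2$ one has $\Box F = y^{1 - k} \big( (y^k - \eps^{2k}) F' \big)'$, and therefore
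\begin{equation} \label{E:Barrier}
\Box \, r^{3 - 2k} \leq -\tfrac{1}{2} \left( k - \tfrac{3}{2} \right) r^{1 - 2k}.
\end{equation}

\subsection{The Lichnerowicz Laplacian}

For any metric, let $L = \nabla^* \nabla - 2\Ro$ on symmetric 2-tensors. This is $\Delta_L$ when the metric is Ricci-flat. For compactly supported $h$, let
\[
Q(h) = \int |\nabla h|^2 - 2 \langle \Ro h, h \rangle.
\]
Expanding the squares gives, for any Lipschitz function $\vartheta$, the usual localization formula
\begin{equation} \label{E:IMS}
Q(h) = Q(h \sin\vartheta) + Q(h \cos\vartheta) - \int |\nabla \vartheta|^2 |h|^2.
\end{equation}
In particular, if $Q \geq 0$ and $0 \leq m \leq \frac{1}{2}$, then
\begin{equation} \label{E:Multiplier}
Q(mh) \leq Q(h) + 2 \int |\nabla m|^2 |h|^2.
\end{equation}

On a complex manifold, let $\alpha_h(X, Y) = \frac{1}{2} \big( h(JX, Y) - h(X, JY) \big)$ be the $(1,1)$-form associated to the Hermitian part of $h$. It depends only on $h$ and $J$. We recall the following from Koiso \cite{Koiso} (see also \cite[Chapter 12]{Besse}).

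\begin{prop} \label{P:Koiso}
Consider a K\"ahler manifold of complex dimension $d$, not necessarily complete, with a parallel holomorphic volume form. Use $h \mapsto \alpha_h$ to identify Hermitian symmetric tensors with real $(1,1)$-forms, and use the volume form to embed the anti-Hermitian ones in $\Lambda^{d - 1, 1}$. Then $L$ corresponds to the Hodge Laplacian. In particular,
\[
Q(h) \geq c \int |d\alpha_h|^2 \geq 0.
\]
\end{prop}

On $B_\eps$ the form $Q$ has a null direction, which corresponds to changing $\eps$. It can be detected by a period. Fix a smooth function $\eta: [0, \infty) \to [0, 1]$ which vanishes on $[0, 1]$ and equals $1$ on $[2, \infty)$, and let
\begin{equation} \label{E:Theta}
\Theta = \eps^2 dd^c \Big( \big( 1 - \eta(\sigma / \eps^2) \big) \log (\sigma / \eps^2) \Big), \qquad \sigma = |z|^2.
\end{equation}
This extends to a smooth closed form on $B_\eps$, with support in $\{\sigma \leq 2\eps^2\}$ and with norm bounded independently of $\eps$. It represents a non-zero multiple of the Poincar\'e dual of the zero section. Hence it spans $H^2_c(B; \R)$, and $\int_B \Theta^k \neq 0$.

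Let $h$ be a section of $\Sym^2(T^*B \oplus \R^{2a})$; that is, a tensor on $B_\eps \times \R^{2a}$ restricted to one slice. Let $q(h)$ be the integral over the slice of $|\nabla h|^2 - 2\langle \Ro h, h \rangle$, with derivatives taken only along $B$, and put
\[
P(h) = \int_B \alpha_h \wedge \Theta^{k - 1}.
\]
Only the component of $h$ in $\Sym^2 T^*B$ contributes to $P(h)$.

\begin{prop} \label{P:Fiber}
For all compactly supported $h$,
\[
q(h) + \eps^{-2k - 2} P(h)^2 \geq c \int_{B_\eps} |\nabla h|^2 + r^{-2} |h|^2.
\]
\end{prop}
\begin{proof}
By scaling we may take $\eps = 1$. The Hardy inequality $\int r^{-2} |h|^2 \leq C \int |\nabla h|^2$ holds on any ALE manifold of dimension greater than 2. Let $\mathcal{H}$ be the completion of the compactly supported sections in the norm $\|\nabla h\|_{L^2}$. Since $|\Rm| = O(r^{-2k - 2})$, both the curvature term of $q$ and the functional $P$ are weakly sequentially continuous on $\mathcal{H}$. Also $q \geq 0$: on $\Sym^2 T^*B$ this is Proposition~\ref{P:Koiso}, and on the other components there is no curvature term.

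If the inequality were false, there would be a sequence of unit vectors in $\mathcal{H}$ along which $q + P^2 \to 0$. A weak limit $h$ is non-zero, since otherwise $q$ would tend to $1$, and it satisfies $q(h) = P(h) = 0$. So $h$ is a section of $\Sym^2 T^*B$ with $Lh = 0$. It decays at infinity, hence is $O(r^{2 - 2k})$ by the standard theory on ALE ends, and hence is in $L^2$. Its two parts therefore give $L^2$ harmonic forms of types $(1,1)$ and $(k - 1, 1)$.

By \cite[Theorem 1A]{Hausel}, the space of $L^2$ harmonic $p$-forms on $B$ is isomorphic to $H^p_c(B)$ for $p < k$, and to the image of $H^k_c(B)$ in $H^k(B)$ for $p = k$. These spaces have dimension at most 1, because $H^p_c(B) \cong H^{p - 2}(\CP^{k - 1})$. A non-zero harmonic form of type $(k - 1, 1)$ is linearly independent of its conjugate, so the anti-Hermitian part of $h$ vanishes. Then $\alpha_h$ is a non-zero $L^2$ harmonic 2-form, and is cohomologous to $t \Theta$ for some $t \neq 0$. This gives $P(h) = t \int \Theta^k \neq 0$, a contradiction.
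\end{proof}

The kernel of $L$ on Calabi's space was also determined in \cite{MV}.

\section{Setup and strategy}

Write points of $\C^{3a} = \C^a \times \C^a \times \C^a$ as $(u, v, w)$. Let $\Gamma < SU(3a)$ be the group generated by the block-scalar matrices
\[
\gamma_1 = (1, \zeta, \zeta), \qquad \gamma_2 = (\zeta, 1, \zeta^{-1}), \qquad \gamma_3 = \gamma_1 \gamma_2 = (\zeta, \zeta, 1).
\]
It is isomorphic to $\Z_k \times \Z_k$, and an element which is trivial on two of the blocks is trivial. There are therefore exactly three axes $V_j$, with stabilizers $\langle \gamma_j \rangle$. On $V_j^\perp \cong \R^{2k}$ there is a complex structure $J_j$ for which $\gamma_j$ is the scalar $\zeta$. These are listed in Table~\ref{Table:Axes}. Up to sign, any two of the $J_j$ are restrictions of a single complex structure on $\R^{6a}$, but all three are not.

\begin{table}[ht] \caption{The three axes}
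\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$j$ & $V_j$ & Normal variables & $J_j$ & Size of the model \\
\hline
\hline
$1$ & $v = w = 0$ & $(v, w)$ & $(i, i)$ & $\eps$ \\
$2$ & $u = w = 0$ & $(u, w)$ & $(i, -i)$ & $\eps$ \\
$3$ & $u = v = 0$ & $(u, v)$ & $(i, i)$ & $1$ \\
\hline
\end{tabular} \label{Table:Axes}
\end{table}

We resolve $V_3$ first. Let $N = B_1$ be Calabi's space in the variables $(u, v)$, and let
\[
Z = (N \times \C^a) / \langle \gamma_1 \rangle.
\]
This is a Ricci-flat K\"ahler orbifold. Its metric $g_Z$ has the potential $\psi(|u|^2 + |v|^2) + |w|^2$, and $\Omega = du \wedge dv \wedge dw$ extends to a parallel volume form.

The fixed set in $N \times \C^a$ of each non-trivial power of $\gamma_1$ is $S_1 \cup S_2$, where $S_1$ and $S_2$ are the parts of $N \times \{0\}$ lying over the linear subspaces $\{v = 0\}$ and $\{u = 0\}$ of $\CP^{k - 1}$. These two submanifolds are \emph{disjoint}. They are exchanged by the isometry $\iota$ of $Z$ induced by
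\[
(u, v, w) \mapsto (v, u, \bar{w}).
\]
The element $\gamma_1$ acts on the normal bundle of $S_1$ as the scalar $\zeta$, so blowing up $S_1$ removes the singularities of $Z$ there. We carry this blow-up over to $S_2$ by means of $\iota$, and call the resulting smooth manifold $M$. The natural map $\pi: M \to \C^{3a} / \Gamma$ resolves each axis $V_j$ by a copy of $B$ with the complex structure $J_j$. The group $K = U(a) \times U(a) \times U(a)$ acts on $M$.

\begin{prop} \label{P:Topology}
The manifold $M$ is simply connected and is not spin.
\end{prop}
\begin{proof}
Let $M^\circ \subset M$ be the preimage of the smooth part of the cone. Its universal cover is the complement of the axes in $\C^{3a}$, so $\pi_1(M^\circ) = \Gamma$. The complement of $M^\circ$ in $M$ is locally a complex hypersurface, so $\pi_1(M^\circ) \to \pi_1(M)$ is onto. Over a small neighborhood of a non-zero point of $V_j$, the manifold $M$ is the product $U_j$ of a ball and a disc bundle over $\CP^{k - 1}$. This set is simply connected and contains a loop representing $\gamma_j$. Hence $\pi_1(M)$ is trivial.

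A spin structure on $M$ would restrict to $M^\circ$ and give a homomorphism $\Gamma \to Spin(6a)$ lifting the inclusion. On $U_j$ the spin structure is unique, so it is the one defined by the $SU(k)$-structure of $B$. Thus the lift $\tilde\gamma_j$ of $\gamma_j$ must be its image under the canonical homomorphism $SU(k) \to Spin(6a)$, where $SU(k)$ acts on $(V_j^\perp, J_j)$.

To compute this image, join the identity to $\zeta$ in $SU(k)$ by the path $\diag(e^{it}, \ldots, e^{it}, e^{-i(k - 1)t})$ for $0 \leq t \leq 2\pi / k$. This differs from the path of scalars $e^{it}$ by one full rotation of a plane, which contributes a sign in the spin group. If $e_u, e_v, e_w \in \mathfrak{spin}(6a)$ are the commuting generators of multiplication by $e^{it}$ on the three blocks, then
\[
\tilde\gamma_1 = -e^{2\pi (e_v + e_w) / k}, \qquad
\tilde\gamma_2 = -e^{2\pi (e_u - e_w) / k}, \qquad
\tilde\gamma_3 = -e^{2\pi (e_u + e_v) / k}.
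\]
So $\tilde\gamma_1 \tilde\gamma_2 = -\tilde\gamma_3$, and no such homomorphism exists.
\end{proof}

The metric is built in three steps. In Section~\ref{S:Tube} we find an exactly Ricci-flat K\"ahler metric on a conical tube around the resolution of $S_1$, and transplant it to $S_2$ by $\iota$. Joining these two metrics to $g_Z$ produces a Ricci tensor of size $\eps^{4a}$. In Section~\ref{S:Linear} we prove a lower bound for $Q$ which is uniform in $\eps$. In Section~\ref{S:Solution} we remove the error by a contraction argument, which can afford to lose a factor of $\eps^{-3a - 2}$.

\section{The metric on a tube} \label{S:Tube}

Similar gluing constructions along a submanifold appear in \cite{JK} and \cite{SS}. Here we need to solve only a scalar equation, and only inside the tube.

\subsection{An approximate solution}

Write $S = S_1$. The part of $N \times \C^a$ lying over $\CP^{k - 1} \setminus \{u = 0\}$ is the total space of a holomorphic vector bundle over $S$, namely the normal bundle, with projection $p(u, v, w) = u$. Define
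\[
\ell = (1 + |u|^{2k})^{1/2k}, \qquad
\sigma = \ell^2 \frac{|v|^2}{|u|^2} + |w|^2, \qquad
r = (\eps^{2k} + \sigma^k)^{1/2k}.
\]
Then $\ell$ is a smooth function on $S$, comparable to one plus the distance from a point, and $\sigma = \psi'(|u|^2) |v|^2 + |w|^2$ is the squared norm on the normal bundle. The K\"ahler form of $Z$ is
\[
\omega_Z = p^* \omega_S + dd^c(\sigma + R), \qquad R = \psi(|u|^2 + |v|^2) - \psi(|u|^2) - \psi'(|u|^2) |v|^2,
\]
where $\omega_S$ is the induced form on $S$.

After taking the quotient and blowing up, we have a bundle $p$ over $S$ with fiber $B$. For $\eps < t < 1$, consider the tube
\[
T(t) = \{ r < t \ell \} \subset M.
\]
On this set $|v| < t |u|$, so it is disjoint from its image under $\iota$. Note also that
\begin{equation} \label{E:rw}
|w| \leq r.
\end{equation}
We will work in $T(4\theta)$, where $\theta$ is a small constant depending only on $a$, and we always assume that $\eps$ is small compared to $\theta$. On $T(4\theta)$, put
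\[
\omega_\eps = p^* \omega_S + dd^c \psi_\eps(\sigma) + dd^c \big( \eta(\sigma / \eps^2) R \big).
\]
This extends smoothly over the exceptional divisor, since $dd^c \log \sigma$ and $\sigma^k$ do. The form $\Omega$ extends to a nowhere-vanishing holomorphic volume form, so $\omega_Z^{3a}$, which is a constant multiple of $\Omega \wedge \bar\Omega$, extends to a smooth volume form. Define $f$ by $\omega_\eps^{3a} = e^f \omega_Z^{3a}$.

To estimate these objects, fix $x_0 \in S$. On a ball of radius $c \, \ell(x_0)$ about $x_0$, choose holomorphic coordinates $x$ centered at $x_0$, and linear holomorphic fiber coordinates $z \in \C^k$, both orthonormal at $x_0$. Then $\sigma = z^* H(x) z$ and $\Omega = F(x) \, dx \wedge dz$, where $H(0) = I$ and $|F(0)| = 1$. We can arrange that, for $j \geq 1$, the $j$-th derivatives of $H$, of $F$, and of the coefficients of $\omega_S$ and $\omega_Z$ are $O(\ell^{-2k - j})$, and that $R = O_r(r^4 \ell^{-2k - 2})$ where $\sigma \geq \eps^2$. For $x_0$ in a compact set this is clear, since $R$ vanishes to fourth order in $z$. For distant $x_0$, take a linear change of the coordinates $u$ and $(v, w)$, and use $\psi(s) = s + O(s^{1 - k})$.

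In such a chart the resolved bundle is the product of a ball with $B$, and it carries the \emph{model metric} $\C^a \times B_\eps$. We compare with the model only on balls of radius $cr$ about points of the fiber over $x_0$.

\begin{lemma} \label{L:Approx}
On $T(4\theta)$, the form $\omega_\eps$ differs from the model by $O_r(r \ell^{-2k - 1})$. In particular it is positive for small $\theta$. Moreover,
\[
f = O_r \big( \eps^{2k} \ell^{-2k - 1} r^{1 - 2k} \big).
\]
\end{lemma}
\begin{proof}
Let $\delta = r \ell^{-2k - 1}$. On the balls in question, $H - I$, $F - F(0)$, and the deviation of $\omega_S$ from the flat form are all $O_r(\delta)$. The function $\psi_\eps(z^* H z) - \psi_\eps(|z|^2)$ depends smoothly on $H$ and on the point of $B$, and vanishes for $H = I$. By scaling, it is $O_r(r^2 \delta)$. The term containing $R$ satisfies the same bound. This proves the first statement. Since the model has the Euclidean volume form, it also shows that $f = O_r(\delta)$, which is the required estimate where $\sigma \leq 4\eps^2$.

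Where $\sigma \geq 2\eps^2$ we have $\omega_\eps = \omega_Z + \tau$, with $\tau = dd^c(\psi_\eps(\sigma) - \sigma)$. Write the model in the same way as $\omega_0 + \tau_0$, with $\omega_0$ flat. Then
\[
\omega_Z - \omega_0 = O_r(\delta), \qquad \tau_0 = O_r \big( (\eps / r)^{2k} \big), \qquad \tau - \tau_0 = O_r \big( (\eps / r)^{2k} \delta \big).
\]
The function $\mathcal{F}(\omega, \tau) = \log \big( (\omega + \tau)^{3a} / \omega^{3a} \big)$ vanishes at $(\omega_0, \tau_0)$, and it vanishes whenever $\tau = 0$. Therefore $f = \mathcal{F}(\omega_Z, \tau) = O_r \big( (\eps / r)^{2k} \delta \big)$.
\end{proof}

\subsection{The Monge-Amp\`ere equation}

Let $b = \eps^{2k} \ell^{-2k - 1} r^{3 - 2k}$, so that $f = O_r(r^{-2} b)$ and $r^{-2} b \leq \eps$.

\begin{prop} \label{P:MA}
If $\theta$ and then $\eps$ are small enough, there is a smooth $K$-invariant function $\phi = O_r(b)$ on $T(2\theta)$ such that $(\omega_\eps + dd^c \phi)^{3a} = \omega_Z^{3a}$.
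\end{prop}
\begin{proof}
In each chart, $b$ is a constant multiple of the model function $r^{3 - 2k}$, times a factor $1 + O_r(r / \ell)$. By (\ref{E:Barrier}) and Lemma~\ref{L:Approx}, the Laplacian of $\omega_\eps$ satisfies $\Box b \leq -c \, r^{-2} b$ on $T(4\theta)$ when $\theta$ is small.

Solve the Dirichlet problem for $\Box$ on an exhaustion of $T(4\theta)$ by $K$-invariant domains. The maximum principle, with $b$ as a barrier, shows that the solutions converge. This gives a linear, $K$-equivariant right inverse $G$ for $\Box$ such that $|\xi| \leq r^{-2} b$ implies $|G\xi| \leq Cb$.

Measure $\xi$ by the supremum of $r^2 b^{-1}$ times its scaled $C^{0, 1/2}$ norm on balls of radius $cr$. By the interior Schauder estimates, the scaled $C^{2, 1/2}$ norm of $G\xi$ on such a ball, centered in $T(3\theta)$, is at most $C b \|\xi\|$. Choose a cutoff function $\chi$ of $r / \ell$ which equals $1$ on $T(5\theta / 2)$ and is supported in $T(3\theta)$. Write
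\[
(\omega_\eps + dd^c \phi)^{3a} = \big( 1 + \Box\phi + \mathcal{Q}(dd^c \phi) \big) \, \omega_\eps^{3a},
\]
where $\mathcal{Q}$ is a polynomial with no constant or linear terms. The map
\[
\xi \mapsto \chi \big( e^{-f} - 1 - \mathcal{Q}(dd^c G\xi) \big)
\]
sends $0$ to an element of norm at most $C$. Because $r^{-2} b \leq \eps$, its Lipschitz constant on any fixed bounded set is $O(\eps)$. So it has an invariant fixed point $\xi$ of bounded norm, and $\phi = G\xi$ solves the equation on $T(5\theta / 2)$. The estimates for the higher derivatives on $T(2\theta)$ follow by differentiating the equation.
\end{proof}

On the region $\theta \ell \leq r \leq 2\theta \ell$ we have
\[
\omega_\eps + dd^c \phi = \omega_Z + dd^c \big( \psi_\eps(\sigma) - \sigma + \phi \big),
\]
and the potential in parentheses is $O_r(\eps^{2k} \ell^{2 - 2k})$. Multiply it by a cutoff function of $r / \ell$, so that the form becomes $\omega_Z$ outside $T(2\theta)$. Do the same near $S_2$, using $\iota$. The result is a complete $K$-invariant metric $g$ on $M$.

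From now on $T(t)$ denotes the union of the two tubes, and $r$ and $\ell$ are defined on both. Let $\rho$ be one plus the $g$-distance from a fixed point outside the tubes. It is uniformly comparable to $1 + |\pi|$, and to $\ell$ on the tubes. The construction gives the following:
\begin{itemize}
\item[(G1)] On each component of $T(\theta)$, the metric $g$ is K\"ahler with a parallel holomorphic volume form. It differs from the model by $O_r(\theta)$, with constants independent of $\theta$.
\item[(G2)] Outside $T(2\theta)$ we have $g = g_Z$. On $T(2\theta) \cap \{r \geq 2\eps\}$ we have $g - g_Z = O_r \big( (\eps / r)^{2k} \big)$.
\item[(G3)] $|\nabla^j \Ric(g)| \leq C_j \, \eps^{2k} \rho^{-2k - 2}$ for all $j$.
\item[(G4)] The rescaled metrics $\eps^{-2} g$ have uniformly bounded geometry to all orders.
\item[(G5)] The metric $g$ is QALE of order $2k$, with transverse models $B_\eps$, $B_\eps$, and $B_1$.
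\end{itemize}
For (G5), observe that at distant points of $S$ our charts differ from the coordinates $(u, v, w)$ by $O(\ell^{-2k})$. The same is true of $H - I$ and of the deviations of $\omega_S$ and $\omega_Z$ from the flat forms, while $dd^c \phi = O_r(\eps \ell^{-2k - 1})$. At distance comparable to $\rho$ from an axis, the model along that axis is flat up to $O(\rho^{-2k})$.

\section{The linear estimate} \label{S:Linear}

The goal of this section is the following Hardy inequality for the metric $g$.

\begin{prop} \label{P:Hardy}
If $\theta$ and then $\eps$ are small enough, then
\[
Q(h) \geq c \int_M \rho^{-2} |h|^2
\]
for all compactly supported $h$, with $c$ independent of $\eps$.
\end{prop}

\subsection{Inside the tubes}

The difficulty is that the null vector of $L$ on $B_\eps$ gives rise to deformations in which the size of the bubble varies slowly along $S$. We control them through the K\"ahler structure, which ties the derivative of a period to $d\alpha_h$.

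\begin{lemma} \label{L:Tube}
If $\theta$ is small and $h$ is compactly supported in $T(\theta)$, then
\[
Q(h) \geq c \int \frac{\eps^2}{r^2 \ell^2} |h|^2.
\]
\end{lemma}
\begin{proof}
It is enough to treat the tube around $S = S_1$. Formula (\ref{E:Theta}), with $\sigma$ the function of Section~\ref{S:Tube}, defines a smooth closed 2-form $\Theta$ on the tube. It is uniformly bounded and is supported in $\{\sigma \leq 2\eps^2\}$. Integration over the fibers of $p$ gives a compactly supported function on $S$,
\[
P_h = p_* (\alpha_h \wedge \Theta^{k - 1}).
\]
In the chart centered at $x_0$, the value $P_h(x_0)$ is the period $P$ of Proposition~\ref{P:Fiber}, applied to the restriction of $h$ to the fiber.

Since $\Theta$ is closed, $dP_h = \pm p_*(d\alpha_h \wedge \Theta^{k - 1})$. The support of $\Theta$ meets each fiber in a set of volume $O(\eps^{2k})$, so
\[
|dP_h|^2 \leq C \eps^{2k} \int_{\text{fiber}} |d\alpha_h|^2.
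\]
The manifold $S$ is ALE of dimension $2a > 2$. Its Hardy inequality and Proposition~\ref{P:Koiso} then give
\begin{equation} \label{E:Period}
\eps^{-2k} \int_S \ell^{-2} P_h^2 \leq C \eps^{-2k} \int_S |dP_h|^2 \leq C \int |d\alpha_h|^2 \leq C \, Q(h).
\end{equation}

Next, fix a fiber, and compare $g$ with the model there by means of (G1). Discard the squares of the derivatives in the directions of $S$. The contribution of the fiber to $Q(h)$ is then at least
\[
q(h) - C\theta \int_{B_\eps} |\nabla h|^2 + r^{-2} |h|^2,
\]
where the derivatives are those along the fiber. For small $\theta$, Proposition~\ref{P:Fiber} absorbs the error. Integrating over $S$, we find that
\begin{equation} \label{E:ModKernel}
c \int r^{-2} |h|^2 \leq Q(h) + C \eps^{-2k - 2} \int_S P_h^2,
\end{equation}
with constants independent of $\theta$.

Apply (\ref{E:ModKernel}) to $mh$, where $m = \eps / \ell$. Since $m$ is a function on $S$, we have $P_{mh} = m P_h$, and the last term is bounded by (\ref{E:Period}). By (\ref{E:Multiplier}) and Proposition~\ref{P:Koiso},
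\[
c \int \frac{\eps^2}{r^2 \ell^2} |h|^2 \leq C \, Q(h) + 2 \int |\nabla m|^2 |h|^2.
\]
Finally, $|\nabla m| \leq C \eps \ell^{-2} \leq C \theta \eps / (r \ell)$ on the tube, so for small $\theta$ the last integral can be moved to the left.
\end{proof}

We now fix $\theta$.

\subsection{Away from the bubbles}

\begin{lemma} \label{L:Outer}
There is a constant $\Lambda \geq 2$ such that, if $h$ is compactly supported and vanishes on the part of the tubes where $r \leq \Lambda \eps$, then
\[
Q(h) \geq 8 \int |w|^{-2} |h|^2.
\]
\end{lemma}
\begin{proof}
Regard $h$ as a tensor on $Z$, and let $Q_Z$ be the quadratic form of $g_Z$. On the cover $N \times \C^a$, this form is the sum of $\int |\nabla_w h|^2$ and the integral over $\C^a$ of the form $q$ on the slices $N \times \{w\}$. The latter is non-negative. The Euclidean Hardy inequality in $\R^{2a}$ therefore gives
\begin{equation} \label{E:HardyZ}
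Q_Z(h) \geq (a - 1)^2 \int |w|^{-2} |h|^2 \geq 9 \int |w|^{-2} |h|^2.
\end{equation}

By (G2),
\[
|Q(h) - Q_Z(h)| \leq C \Lambda^{-2k} \int_{T(2\theta)} |\nabla h|^2 + r^{-2} |h|^2.
\]
Let $m$ be a function of $r / \ell$ with values in $[0, \frac{1}{2}]$, equal to $\frac{1}{2}$ on $T(2\theta)$ and supported in $T(3\theta)$. On $T(3\theta)$, both $|\nabla m|^2$ and the curvature of $g_Z$ are $O(r^{-2})$. So (\ref{E:Multiplier}) for $Q_Z$, followed by (\ref{E:rw}) and (\ref{E:HardyZ}), gives
\[
\int_{T(2\theta)} |\nabla h|^2 + r^{-2} |h|^2 \leq C \, Q_Z(mh) + C \int_{T(3\theta)} r^{-2} |h|^2 \leq C \, Q_Z(h).
\]
Hence $Q(h) \geq (1 - C \Lambda^{-2k}) Q_Z(h)$. The norms and volume forms of $g$ and $g_Z$ agree up to a factor $1 + O(\Lambda^{-2k})$ on the support of $h$, so the lemma holds for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Hardy}]
Let $0 < \lambda < 1$ be a constant to be chosen, and define
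\[
\kappa(s) = \min \Big\{ 1, \, \max \big\{ \lambda s, \, (2s / \theta)^{3/2} \big\} \Big\}.
\]
Then $0 \leq s \kappa'(s) \leq \frac{3}{2} \kappa(s)$, and $\kappa(s) = 1$ for $s \geq \theta / 2$. Put
\[
\vartheta = 2 \arctan \Big( \eta \big( r / (\Lambda \eps) \big) \, \kappa(r / \ell) \Big)
\]
on $T(\theta)$, and $\vartheta = \pi / 2$ elsewhere. Lemma~\ref{L:Outer} applies to $h \sin\vartheta$, and Lemma~\ref{L:Tube} applies to $h \cos\vartheta$. Let $E$ be the part of the tubes where $r \leq 2\Lambda\eps$.

On $T(\theta) \setminus E$ we have $|\nabla \log(r / \ell)| \leq (1 + C\theta) / r$, and we may assume that $\theta$ was chosen so that this is at most $4 / (3r)$. Hence
\[
|\nabla \vartheta| = \sin\vartheta \, \big| \nabla \log \kappa(r / \ell) \big| \leq \frac{2 \sin\vartheta}{r} \leq \frac{2 \sin\vartheta}{|w|}.
\]
On $E$, once $\eps$ is small in terms of $\lambda$ and $\Lambda$, we have $\kappa(r / \ell) = \lambda r / \ell$. So there $|\nabla \vartheta| \leq C \lambda / \ell$ and $\cos\vartheta \geq \frac{1}{2}$. The localization formula (\ref{E:IMS}) now yields
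\[
Q(h) \geq 4 \int_{M \setminus E} \frac{\sin^2 \vartheta}{|w|^2} |h|^2 + \big( c \Lambda^{-2} - C \lambda^2 \big) \int_E \ell^{-2} |h|^2.
\]
Choose $\lambda$ so that the last coefficient is positive. On $T(\theta) \setminus E$ we have $\sin\vartheta \geq \kappa(r / \ell) \geq \lambda r / \ell \geq \lambda |w| / \ell$. Outside $T(\theta)$ we have $\sin\vartheta = 1$ and $|w| \leq C\rho$. Thus the right-hand side is at least $c \int \rho^{-2} |h|^2$.
\end{proof}

\section{The Ricci-flat metric} \label{S:Solution}

\subsection{Existence}

We use DeTurck's gauge \cite{DeTurck}. For $\tg = g + h$, let $W$ be the vector field obtained by tracing, with respect to $\tg$, the difference between the Levi-Civita connections of $\tg$ and $g$. Then
\begin{equation} \label{E:DeTurck}
2 \Ric(\tg) - \mathcal{L}_W \tg = 2 \Ric(g) + Lh + \Ric(g) * h + \mathcal{N}(h).
\end{equation}
Here $*$ denotes a contraction, and $\mathcal{N}(h)$ is a sum of terms of the forms $h * \nabla^2 h$, $\nabla h * \nabla h$, and $\Rm * h * h$, with coefficients which are universal smooth functions of $h$.

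Let $s = 3a + 3$, so that $s > \frac{n}{2} + 2$. Let $\mathcal{X}$ and $\mathcal{Y}$ be the Banach spaces of $K$-invariant symmetric 2-tensors with the norms
\[
\|h\|_{\mathcal{X}}^2 = \sum_{j = 0}^{s} \int \rho^{-2} |\eps^j \nabla^j h|^2, \qquad
\|\xi\|_{\mathcal{Y}}^2 = \sum_{j = 0}^{s - 2} \int \rho^2 |\eps^j \nabla^j \xi|^2.
\]

\begin{lemma} \label{L:Inverse}
The operator $L$ has a right inverse $\mathcal{G}: \mathcal{Y} \to \mathcal{X}$ whose norm is bounded independently of $\eps$.
\end{lemma}
\begin{proof}
By Proposition~\ref{P:Hardy}, $Q$ is an inner product on the compactly supported tensors, and pairing with $\xi$ is a functional of norm at most $C \|\rho \xi\|_{L^2}$. The Riesz representation theorem gives a weak solution of $Lh = \xi$ with $\|\rho^{-1} h\|_{L^2} \leq C \|\rho \xi\|_{L^2}$. It depends linearly and $K$-equivariantly on $\xi$. By (G4), the interior elliptic estimates hold uniformly on balls of radius comparable to $\eps$. Summing them over a uniformly locally finite cover gives $\|h\|_{\mathcal{X}} \leq C \|\xi\|_{\mathcal{Y}}$.
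\end{proof}

The symmetry turns these integral bounds into pointwise decay. Let $|h|_x$ be the $H^s$ norm of $h$ on the $\eps$-ball about $x$, after rescaling this ball to unit size:
\[
|h|_x^2 = \eps^{-n} \sum_{j = 0}^{s} \int_{B(x, \eps)} |\eps^j \nabla^j h|^2.
\]

\begin{lemma} \label{L:Decay}
For $h \in \mathcal{X}$ we have $|h|_x \leq C \eps^{-3a} \rho(x)^{3/2 - a} \|h\|_{\mathcal{X}}$.
\end{lemma}
\begin{proof}
For bounded $\rho(x)$ this is immediate. For large $\rho(x)$, one of $|u|$, $|v|$, $|w|$ is at least $c\rho(x)$ at $\pi(x)$, and the corresponding factor $U(a)$ moves that coordinate over a sphere of dimension $2a - 1$. The map $\pi$ sends unit balls to sets of bounded diameter. So the orbit of $x$ contains at least $c \rho(x)^{2a - 1}$ points whose unit balls are disjoint. By invariance,
\[
c \, \rho(x)^{2a - 1} \rho(x)^{-2} \eps^{n} |h|_x^2 \leq \|h\|_{\mathcal{X}}^2. \qedhere
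\]
\end{proof}

Since $a \geq 4$, we have $\rho^{3/2 - a} \leq \rho^{-2}$. Apply the Sobolev multiplication theorem on each rescaled ball, and sum. As long as $\eps^{-3a} \|h\|_{\mathcal{X}}$ and $\eps^{-3a} \|h'\|_{\mathcal{X}}$ are small, this gives
\[
\|\mathcal{N}(h) - \mathcal{N}(h')\|_{\mathcal{Y}} \leq C \eps^{-3a - 2} \big( \|h\|_{\mathcal{X}} + \|h'\|_{\mathcal{X}} \big) \|h - h'\|_{\mathcal{X}}.
\]
The factor $\rho^{-2}$ from Lemma~\ref{L:Decay} accounts for the difference between the weights of $\mathcal{X}$ and $\mathcal{Y}$. The volume of $\{\rho \leq t\}$ is $O(t^{6a})$, so (G3) and $2k = 4a$ give
\[
\|\Ric(g)\|_{\mathcal{Y}} \leq C \eps^{4a}, \qquad \|\Ric(g) * h\|_{\mathcal{Y}} \leq C \eps^{4a} \|h\|_{\mathcal{X}}.
\]
It follows that, for a suitable $C_0$ and all small $\eps$, the map
\[
h \mapsto -\mathcal{G} \big( 2\Ric(g) + \Ric(g) * h + \mathcal{N}(h) \big)
\]
preserves the ball of radius $C_0 \eps^{4a}$ in $\mathcal{X}$, and has Lipschitz constant $O(\eps^{a - 2})$ there. Let $h$ be its fixed point. By Lemma~\ref{L:Decay} and elliptic regularity, $h$ is smooth and
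\begin{equation} \label{E:Final}
|\nabla^j h| \leq C_j \, \eps^{a - j} \rho^{3/2 - a} \qquad \text{for all } j.
\end{equation}
So $\tg = g + h$ is a complete metric of bounded geometry, and by (G5) it is QALE of order $a - \frac{3}{2}$ with the stated models.

By (\ref{E:DeTurck}), we have $2\Ric(\tg) = \mathcal{L}_W \tg$. We show that $W = 0$ by the argument of \cite{FLW}. Computing with respect to $\tg$, with $\Delta = \tr \nabla^2$, the contracted Bianchi identity gives $\Delta W = -\Ric(W)$. Also $2\Ric(W, W) = W(|W|^2)$. Therefore
\[
\Delta |W|^2 + W(|W|^2) = 2 |\nabla W|^2 \geq 0.
\]
By (\ref{E:Final}), $|W|$ tends to zero at infinity, so the maximum principle shows that $W = 0$. Thus $\tg$ is Ricci-flat, and part (i) of Theorem~A is proved.

\subsection{Holonomy}

Let $x_j$ be a sequence which tends to infinity in $M$. By the QALE property, a subsequence of the pointed manifolds $(M, \tg, x_j)$ converges smoothly to $\R^n$, to $\R^{2a} \times B_\eps$, or to $\R^{2a} \times B_1$. Each of these is spin.

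Suppose that $(M, \tg)$ were a Riemannian product $M_1 \times M_2$ with factors of positive dimension. Both factors would be non-compact, by the Bishop inequality and the Euclidean volume growth of $M$. Keep a point of $M_1$ fixed, and let a point of $M_2$ tend to infinity. The limit is a product with $M_1$ as a factor, so $M_1$ is spin. In the same way $M_2$ is spin, and this contradicts Proposition~\ref{P:Topology}. By the de Rham theorem, the holonomy of $\tg$ is therefore irreducible.

An irreducible Ricci-flat metric is not locally symmetric. By Berger's classification \cite[Chapter 10]{Besse}, the holonomy group of the simply-connected manifold $M$ is one of $SO(n)$, $SU(n/2)$, $Sp(n/4)$, $G_2$, or $Spin(7)$. The last four groups are simply connected, and would give $M$ a spin structure. This proves part (ii).

\subsection{Stability}

Let $\widetilde{Q}$ be the quadratic form of $\tg$, and let $\xi$ be a compactly supported symmetric tensor. By (\ref{E:Final}) and (G4),
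\[
|\widetilde{Q}(\xi) - Q(\xi)| \leq C \eps^a \int \rho^{-2} \big( |\nabla \xi|^2 + \eps^{-2} |\xi|^2 \big).
\]
Apply (\ref{E:Multiplier}) with $m = 1 / (2\rho)$, and use $|\Rm(g)| \leq C \eps^{-2}$ and Proposition~\ref{P:Hardy}. This gives
\[
\int \rho^{-2} |\nabla \xi|^2 \leq C \, Q(\xi) + C \eps^{-2} \int \rho^{-2} |\xi|^2 \leq C \eps^{-2} Q(\xi).
\]
Hence $\widetilde{Q}(\xi) \geq (1 - C \eps^{a - 2}) Q(\xi)$, and part (iii) follows from Proposition~\ref{P:Hardy}. The proof of Theorem~A is complete.

\begin{remark}
The ratio $\eps$ between the sizes of the transverse models can be read off from the limits at infinity. So no two of these metrics are homothetic.
\end{remark}

\section{Consequences} \label{S:Consequences}

It remains to deduce the two statements announced in the introduction.

\begin{corollaryb}
In every dimension $n \geq 24$ there is a complete, simply-connected, linearly stable Ricci-flat manifold whose tangent cone at infinity is $\R^n / \Gamma$ for a finite group $\Gamma$, and which has no parallel spinor.
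\end{corollaryb}
\begin{proof}
Let $M$ be the manifold of Theorem~A with $a = 4$, and take $M \times \R^{n - 24}$. By the QALE property, its tangent cone at infinity is $(\C^{12} / \Gamma) \times \R^{n - 24}$. It is not spin, so it has no parallel spinor. A symmetric tensor on the product splits into a symmetric tensor, some 1-forms, and some functions on each slice $M \times \{\text{point}\}$. The quadratic form is non-negative on the first of these by Theorem~A, and it has no curvature term on the others. The derivatives along $\R^{n - 24}$ contribute non-negatively, so the product is linearly stable.
\end{proof}

\begin{corollaryc}
The cone $\R^{6a} / \Gamma$ of Theorem~A is a non-collapsed pointed limit of smooth complete Ricci-flat manifolds, but it has no crepant resolution with respect to any orthogonal complex structure for which $\Gamma < SU(3a)$.
\end{corollaryc}
\begin{proof}
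The cone is the limit of the rescalings $(M, t^2 \tg)$ as $t \to 0$. For the second assertion, let $J$ be such a complex structure. It commutes with $\Gamma$, so it preserves each $V_j^\perp$. On that space $\gamma_j$ has the eigenvalue $\zeta$ with some multiplicity $p_j$, and the eigenvalue $\zeta^{-1}$ with multiplicity $k - p_j$. Since its determinant is $1$, we have $p_j \in \{0, a, k\}$.

If $p_j \in \{0, k\}$, then $J = \pm J_j$ on $V_j^\perp$. By Table~\ref{Table:Axes}, this cannot hold for all three values of $j$. So $p_j = a$ for some $j$. Then every non-trivial power of $\gamma_j$ has age $a > 1$, and by the Reid-Tai criterion \cite{Reid} the cone has terminal singularities along $V_j \setminus 0$. A crepant resolution would have no exceptional divisors over this set. But quotient singularities are $\mathbb{Q}$-factorial, so a resolution without exceptional divisors is an isomorphism, which is impossible.
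\end{proof}

\end{document}
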